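\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\exlink}{\operatorname{ex}_{\rm link}}
\newcommand{\pilink}{\pi_{\rm link}}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\begin{document}
\title{\bf\Large Projective planes are optimal in F\"uredi's link problem for large $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
F\"uredi asked for the largest asymptotic edge density $\pilink(t)$ of a $3$-graph all of whose vertex links are $t$-partite. Hou, Hou, Liu, Zeng and Zhang recently showed that $\pilink(t)\le 1-t^{-1}-t^{-2}/12$. We prove that $\pilink(t)\le (t-1)^2/(t^2-t+2)$ for every $t\ge60$, with equality if and only if there is a projective plane of order $t-1$. Thus Goldwasser's construction is optimal, and F\"uredi's problem is solved, whenever $t-1\ge59$ is a prime power.

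The same result holds when the links are only required to be $K_{t+1}$-free. This determines the Tur\'an densities of infinitely many $3$-uniform generalized daisies. For all $r,t\ge3$, we also bound the Tur\'an density of the $r$-uniform generalized daisy by $1-t^{-1}-2/(t^2+6t+6)$, where the constant $2$ is best possible.
\end{abstract}

\section{Introduction}\label{SEC:Intro}

An \emph{$r$-graph} $\HH$ is a family of $r$-element subsets, called edges, of a finite set $V(\HH)$, and $|\HH|$ is the number of edges. When $r=3$, the \emph{link} $L_{\HH}(x)$ of a vertex $x$ is the graph formed by the pairs $yz$ with $xyz\in\HH$. Let $\exlink(n,t)$ be the largest size of an $n$-vertex $3$-graph whose links are all $t$-partite, and put
\[
    \pilink(t):=\lim_{n\to\infty}\frac{\exlink(n,t)}{\binom n3}.
\]
Erd\H{o}s and S\'os conjectured that $\pilink(2)=1/4$ (see~\cite{FF84}), and in 2004 F\"uredi posed the problem of finding $\pilink(t)$ in general (see~\cite[Problem~14]{MPS11}). Throughout the paper we write
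\[
    \rho_t:=\frac{(t-1)^2}{t^2-t+2}=1-\frac1t-\frac{2(t-1)}{t(t^2-t+2)}.
\]
Note that $\rho_t>1-1/t-2/t^2$. The following lower bound is due to Goldwasser; see~\cite{HHLZZ26} and Section~\ref{SEC:Lower}.

\begin{theorem}[Goldwasser]\label{THM:Goldwasser}
    If there is a projective plane of order $t-1$, then $\pilink(t)\ge\rho_t$.
\end{theorem}

Tur\'an's theorem, applied to each link, gives $\pilink(t)\le1-1/t$. Hou--Hou--Liu--Zeng--Zhang~\cite{HHLZZ26} improved this to
\begin{equation}\label{EQ:old}
    \pilink(t)\le1-\frac1t-\frac1{12t^2},
\end{equation}
which leaves a factor of about $24$ between the second-order terms of the two bounds. Our first result closes the gap completely for large $t$.

\begin{theorem}\label{THM:link}
    Let $t\ge60$. Then $\pilink(t)\le\rho_t$, with equality if and only if there is a projective plane of order $t-1$. In particular, if $t-1\ge59$ is a prime power, then
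    \[
        \pilink(t)=\frac{(t-1)^2}{t^2-t+2}.
    \]
\end{theorem}

Some restriction on $t$ is necessary: Yang~\cite{Yang26} recently disproved the Erd\H{o}s--S\'os conjecture, so $\pilink(2)>1/4=\rho_2$. We have not optimized the threshold $60$, and we do not determine $\pilink(t)$ below it.

As in~\cite{HHLZZ26}, the upper bound comes from a Tur\'an problem. For an $r$-graph $F$, let $\ex(n,F)$ be the largest size of an $n$-vertex $r$-graph containing no copy of $F$, and let $\pi(F):=\lim_{n\to\infty}\ex(n,F)/\binom nr$. The \emph{generalized daisy} $\DD_{r,t}$ of Bollob\'as--Leader--Malvenuto~\cite{BLM11} arises from $K_t$ by adding the same $r-2$ new vertices to all edges. A $3$-graph is $\DD_{3,t+1}$-free exactly when its links are $K_{t+1}$-free, so $\pilink(t)\le\pi(\DD_{3,t+1})$. Averaging over links shows that $\pi(\DD_{r,t+1})$ is nonincreasing in $r$. Ellis--Ivan--Leader~\cite{EIL24} proved that, when $t-1$ is a prime power,
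\begin{equation}\label{EQ:EIL}
    \pi(\DD_{r,t+1})\ge\prod_{i=1}^\infty\left(1-\frac1{(t-1)^i}\right)=1-\frac1t-\frac2{t^2}-O(t^{-3})
    \qquad\text{for all }r.
\end{equation}
For later work on lower bounds for daisies, see~\cite{Feng26,Pej26}.

In the other direction, the bound~\eqref{EQ:old} was proved in~\cite{HHLZZ26} for $\pi(\DD_{r,t+1})$ as well. Two neighbouring problems have been solved exactly for prime powers $t-1$. Van der Pol--Walsh--Wigal~\cite{PWW25} settled the Tur\'an problem for $\DD_{r,t+1}$ among basis hypergraphs of matroids, and Luo~\cite{Luo26} determined the positive codegree density of $\DD_{r,t+1}$. Although this is not stated there, Luo's inequalities combined with Cauchy--Schwarz also give
\begin{equation}\label{EQ:Luo}
    \pi(\DD_{r,t+1})\le\frac{(t-2)(t-1)^{r-1}}{(t-1)^r-1}=1-\frac1t-\frac1{t^2}+O(t^{-3})
\end{equation}
for $r,t\ge3$. For large $t$, this is the strongest upper bound that we know how to extract from earlier work. Our main result is the following.

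\begin{theorem}\label{THM:daisy}
    Let $t\ge60$. Then $\pi(\DD_{3,t+1})\le\rho_t$, with equality if and only if there is a projective plane of order $t-1$.
\end{theorem}

Theorem~\ref{THM:link} follows at once from Theorems~\ref{THM:Goldwasser} and~\ref{THM:daisy}. The analogous statement for $t=3$ is the conjecture $\pi(\DD_{3,4})=1/2$ of~\cite{BLM11}, which remains open. We also obtain exact Tur\'an numbers for infinitely many $n$.

\begin{corollary}\label{COR:exact}
    For all $t\ge60$ and $n\ge2$,
    \[
        \exlink(n,t)\le\ex(n,\DD_{3,t+1})\le\rho_t\,\frac{n^3-n}6.
    \]
    Both inequalities are equalities if there is a projective plane of order $t-1$ and $n$ is a power of $t^2-t+1$.
\end{corollary}

A shorter form of the argument applies to every $t\ge3$.

\begin{theorem}\label{THM:all}
    For all $r\ge3$ and $t\ge3$,
    \[
        \pilink(t)\le1-\frac1t-\frac2{t^2+2t+6}
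        \qquad\text{and}\qquad
        \pi(\DD_{r,t+1})\le1-\frac1t-\frac2{t^2+6t+6}.
    \]
\end{theorem}

Both bounds improve on those of~\cite{HHLZZ26} for every $t\ge3$. The first improves on the case $r=3$ of~\eqref{EQ:Luo} for $t\ge4$, and the second improves on~\eqref{EQ:Luo} for $t\ge9$ and all $r$. For $t=3$, flag algebras give a better bound~\cite{FV13}. By~\eqref{EQ:EIL} and Theorem~\ref{THM:all}, for prime powers $t-1$ we have
\[
    \pi(\DD_{r,t+1})=1-\frac1t-\frac2{t^2}+O(t^{-3})
\]
uniformly in $r\ge3$.

We now describe the method and its sources. The proof in~\cite{HHLZZ26} approximates links by $t$-partite graphs using F\"uredi's stability theorem~\cite{Fur15}, and then finds a link that violates Tur\'an's theorem on one part of another link. We use F\"uredi's theorem too, but only to control error terms. The main term comes from an inequality for two clique-free graphs on a common vertex set (Lemma~\ref{LEM:two}), which we apply to the links of $z$ and $w$ on the neighbourhood of the pair $zw$. Luo~\cite{Luo26} earlier applied a weighted inequality to these same graphs. Our lemma strengthens the two-graph case of Luo's inequality, and its proof adapts an exchange argument of Fajtlowicz~\cite{Faj78}.

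The lemma forces the links to contain many triples that span exactly one edge. We show that the cheapest way for the link of $x$ to contain them is to have a set of vertices, of weight $1/(t^2-t+1)$, that is cut off from the rest of the link. In Goldwasser's construction this set is the class of $x$. Finally, we work with an optimal vertex weighting, which bounds the edge density inside these sets by that of the whole $3$-graph. This accounts exactly for the recursive part of the construction.

\paragraph{Organization of the paper.}
Section~\ref{SEC:Lower} recalls Goldwasser's construction and deduces Corollary~\ref{COR:exact} from Theorem~\ref{THM:daisy}. Theorem~\ref{THM:daisy} is proved in Section~\ref{SEC:Main}, and Theorem~\ref{THM:all} in Section~\ref{SEC:All}.

\section{The lower bound construction}\label{SEC:Lower}

We describe the iterated blow-up of an arbitrary $3$-graph, since Corollary~\ref{COR:exact} needs it in this generality.

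Let $\HH$ be a $3$-graph on $n\ge2$ vertices, and put $\lambda:=6|\HH|/(n^3-n)$. Let $\HH_1:=\HH$. To obtain $\HH_{k+1}$, blow up each vertex of $\HH$ to a class of size $N=n^k$ and place a copy of $\HH_k$ in each class. If $6|\HH_k|=\lambda(N^3-N)$, then
\[
    6|\HH_{k+1}|=\lambda(n^3-n)N^3+n\lambda(N^3-N)=\lambda\bigl((nN)^3-nN\bigr).
\]
Hence
\begin{equation}\label{EQ:iterate}
    |\HH_k|=\lambda\,\frac{n^{3k}-n^k}6\qquad\text{for all }k\ge1.
\end{equation}
Each link of $\HH_{k+1}$ is the vertex-disjoint union of a link of $\HH_k$ and a blow-up of a link of $\HH$. So if the links of $\HH$ are all $t$-partite, or all $K_{t+1}$-free, then the same is true of every $\HH_k$.

\begin{proof}[Proof of Theorem~\ref{THM:Goldwasser}]
    A projective plane of order $t-1$ has $m=t^2-t+1$ points, with $t$ points on each line and $t$ lines through each point. Let $\HH$ consist of its non-collinear triples. The lines through $x$ give a proper $t$-colouring of $L_{\HH}(x)$. Since $6|\HH|=m(m-1)(m-t)$, we have $\lambda=(m-t)/(m+1)=\rho_t$. Now apply~\eqref{EQ:iterate}.
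\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:exact}, assuming Theorem~\ref{THM:daisy}]
    If $\HH$ is $\DD_{3,t+1}$-free, then letting $k\to\infty$ in~\eqref{EQ:iterate} gives $\lambda\le\pi(\DD_{3,t+1})\le\rho_t$. This is the upper bound. When $n$ is a power of $m$, it is attained by the $3$-graphs of the preceding proof.
\end{proof}

\section{Proof of Theorem~\ref{THM:daisy}}\label{SEC:Main}

For the rest of the paper, $t\ge3$ and
\[
    q:=t-1,\qquad \theta:=1-\frac1t,\qquad m:=t^2-t+1.
\]
Thus $m-1=qt=\theta t^2$ and $\rho_t=\theta(m-1)/(m+1)$.

A \emph{weighting} of a finite set $V$ is a probability measure $\mu=(\mu_v)_{v\in V}$. Inside $\Prob$ and $\E$, vertices are drawn independently from $\mu$, and the weight of a set of ordered tuples is its product measure. A pair or triple with a repeated vertex is never an edge. In particular, each vertex of a graph is one of its own non-neighbours.

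For a graph $G$ on $V$ and sets $A,A'\subseteq V$, let
\[
    e_G(A,A'):=\Prob(y\in A,\ z\in A',\ yz\in G),\qquad
    e_G(A):=e_G(A,A),\qquad
    \bar e_G(A):=\mu(A)^2-e_G(A).
\]
Let $\rho(G):=e_G(V)$, let $d_G(y)$ be the weight of the neighbourhood of $y$, and define
\begin{align*}
    S(G)&:=\E\, d_G(y)^2,\\
    T(G)&:=\Prob(yz,yw\in G,\ zw\notin G),\\
    U(G)&:=\Prob(yz,yw\notin G,\ zw\in G).
\end{align*}
Splitting the event $\{zw\in G,\ zy\notin G\}$ according to whether $wy\in G$, we get
\begin{equation}\label{EQ:identity}
    \rho(G)-S(G)=T(G)+U(G).
\end{equation}

For a $3$-graph $\HH$ on $V$, we regard $L(x)=L_{\HH}(x)$ as a graph on $V$ in which $x$ is isolated. We write
\[
    N_{\HH}(x,y):=\{z:xyz\in\HH\},\qquad d_{\HH}(x,y):=\mu(N_{\HH}(x,y)).
\]
The \emph{density} of $(\HH,\mu)$ is $\Prob(xyz\in\HH)$. We call $(\HH,\mu)$ \emph{optimal} if $\mu$ maximizes the density among all weightings of $V$ and all weights are positive. Given any $n$-vertex $3$-graph $\HH$, we may take a maximizing weighting and delete the vertices of weight zero. This gives an optimal pair of density at least $6|\HH|/n^3$. It therefore suffices to bound the densities of optimal pairs.

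We need four lemmas. The first lists consequences of the usual optimality conditions for hypergraph Lagrangians; compare~\cite{FR84}.

\begin{lemma}\label{LEM:optimal}
    Let $(\HH,\mu)$ be optimal, with density $\rho$. Then
    \begin{enumerate}[label=\textup{(\alph*)}]
        \item $\rho(L(x))=\rho$ for every vertex $x$;
        \item $\Prob(xyz\in\HH,\ x,y,z\in A)\le\rho\,\mu(A)^3$ for every $A\subseteq V$;
        \item $d_{\HH}(y,z)\le2d_{\HH}(x,y)+2d_{\HH}(x,z)$ for all vertices $x,y,z$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    For (b), compare $\mu$ with $\mu$ conditioned on $A$. Next, let $f\in\mathbb R^V$ have sum zero. For small $|\varepsilon|$, the vector $\mu+\varepsilon f$ is a weighting, and its density is
    \[
        \rho+3\varepsilon\sum_vf_v\,\rho(L(v))+3\varepsilon^2\sum_{u,v}f_uf_v\,d_{\HH}(u,v)+O(\varepsilon^3).
    \]
    The linear term vanishes for all such $f$, which gives (a). The quadratic term is then nonpositive, and taking $f=2\mathbf 1_x-\mathbf 1_y-\mathbf 1_z$ gives (c).
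\end{proof}

The second lemma is a weighted form of F\"uredi's stability theorem~\cite{Fur15}. We include his proof, which uses the degree majorization algorithm of Erd\H{o}s. Given a graph and a partition of a set $W$ of its vertices, call an ordered pair in $W^2$ \emph{bad} if it is an edge inside a part, and \emph{missing} if it is a non-edge between two different parts.

\begin{lemma}\label{LEM:Furedi}
    Let $G$ be a graph with a weighting $\mu$, and suppose that $G[W]$ is $K_{k+1}$-free. Put $h:=\mu(W)$ and $\tau:=(1-1/k)h^2-e_G(W)$. Then there is a partition $W=V_1\cup\dots\cup V_k$, possibly with empty parts, such that
    \[
        B\le\tau-I\qquad\text{and}\qquad M\le2(\tau-I),
    \]
    where $B$ and $M$ are the weights of the bad and the missing pairs, and $I:=\sum_i(\mu(V_i)-h/k)^2$. In particular, $\tau\ge I\ge0$, and every part has weight at most $1/k+\sqrt I$.
\end{lemma}

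\begin{proof}
    Set $W_1:=W$. While $W_i\ne\emptyset$, choose $v_i\in W_i$ whose set $V_i$ of non-neighbours in $W_i$ has the least weight, and set $W_{i+1}:=W_i\setminus V_i$. The vertices $v_i$ form a clique, so there are at most $k$ steps. For $y\in V_i$, the non-neighbours of $y$ in $W_i$ weigh at least $\mu(V_i)$. Hence its neighbours in $V_i$ weigh no more than its non-neighbours in $W_{i+1}$. Summing over $y$ with weights $\mu_y$ gives $B\le M/2$. Moreover,
    \[
        e_G(W)=h^2-\sum_i\mu(V_i)^2-M+B=\Bigl(1-\frac1k\Bigr)h^2-I-M+B.
    \]
    Thus $\tau-I=M-B\ge M/2\ge B$.
\end{proof}

The inequality $\tau\ge0$ is the Motzkin--Straus theorem~\cite{MS65}. The third lemma combines the method of Motzkin and Straus with the argument behind Fajtlowicz's bound $\alpha\ge2n/(\Delta+\omega+1)$ on the independence number~\cite{Faj78}. For a related Motzkin--Straus-type inequality for a single graph, see~\cite{AKP}.

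\begin{lemma}\label{LEM:two}
    Let $G_1,G_2$ be graphs on a weighted set $V$, and suppose that $G_1[A]$ and $G_2[A]$ are $K_{q+1}$-free. Then
    \[
        \bar e_{G_1}(A)+q\,\bar e_{G_1\cup G_2}(A)\ge\frac2q\,\mu(A)^2.
    \]
\end{lemma}

\begin{proof}
    By homogeneity we may assume that $A=V$. The left-hand side is the quadratic form $\sum_{u,v}a_{uv}\mu_u\mu_v$, where $a_{uv}$ equals $0$ if $uv\in G_1$, equals $1$ if $uv\in G_2\setminus G_1$, and equals $q+1$ otherwise. Let $Q$ be its minimum over all weightings, and let $\mu$ be a minimizer whose support $X$ is as small as possible.

    If distinct $u,v\in X$ were adjacent in neither graph, then $a_{uu}+a_{vv}-2a_{uv}=0$. The form would be affine in the direction $\mathbf 1_u-\mathbf 1_v$, and we could shrink the support. So $X$ is a clique of $G_1\cup G_2$. Let $\bar N(v)$ be the set of non-neighbours of $v$ in $G_1[X]$, including $v$. The first-order condition at the minimum now reads
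    \begin{equation}\label{EQ:KKT}
        Q=\sum_ua_{uv}\mu_u=q\mu_v+\mu(\bar N(v))\qquad\text{for all }v\in X.
    \end{equation}

    Among the cliques of $G_1[X]$ with the most vertices, choose one, $K$, of the largest weight. Every vertex of $X$ lies in $\bar N(v)$ for at least one $v\in K$. For $v\in K$, let $X_v$ be the set of vertices of $X$ whose only $G_1$-non-neighbour in $K$ is $v$.

    If $y,z\in X_v$ were adjacent in $G_1$, then $(K\setminus\{v\})\cup\{y,z\}$ would be a larger clique. Hence $X_v$ is a clique of $G_2$, and $|X_v|\le q$. Each $y\in X_v$ can replace $v$ in $K$, so $\mu_y\le\mu_v$. Therefore $\mu(X_v)\le q\mu_v$, and~\eqref{EQ:KKT} gives
    \[
        qQ\ge|K|\,Q\ge\sum_{v\in K}\bigl(\mu(X_v)+\mu(\bar N(v))\bigr)\ge2,
    \]
    because the last sum counts every vertex of $X$ at least twice.
\end{proof}

The fourth lemma transfers this inequality to links. For a weighted graph $G$, define
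\begin{equation}\label{EQ:Phi}
    \Phi(G):=U(G)+\frac{T(G)}q-\frac{2S(G)}{q^2}
    =\frac{q-1}q\,U(G)+\frac1q\left(\rho(G)-\frac{q+2}q\,S(G)\right),
\end{equation}
where the two expressions agree by~\eqref{EQ:identity}.

\begin{lemma}\label{LEM:global}
    If $\HH$ is a $\DD_{3,t+1}$-free $3$-graph with any weighting, then $\E\,\Phi(L(x))\ge0$.
\end{lemma}

\begin{proof}
    Fix $z,w$ and put $A:=N_{\HH}(z,w)$. This set is the neighbourhood of $w$ in $L(z)$ and of $z$ in $L(w)$. Hence $L(z)[A]$ and $L(w)[A]$ are $K_{q+1}$-free, and Lemma~\ref{LEM:two} gives
    \[
        \bar e_{L(z)}(A)+q\,\bar e_{L(z)\cup L(w)}(A)\ge\frac2q\,d_{\HH}(z,w)^2.
    \]
    Now average over $z$ and $w$. We have $\E\,\bar e_{L(z)}(A)=\E\,T(L(z))$ and $\E\,d_{\HH}(z,w)^2=\E\,S(L(z))$. Finally,
    \begin{align*}
        \E\,\bar e_{L(z)\cup L(w)}(A)
        &=\Prob(xzw,yzw\in\HH,\ xyz,xyw\notin\HH)\\
        &\le\Prob(xzw\in\HH,\ xyz,xyw\notin\HH)=\E\,U(L(x)).
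    \end{align*}
    Dividing by $q$ proves the lemma.
\end{proof}

We can now state the main estimate. In a weighted $\DD_{3,t+1}$-free $3$-graph $\HH$, call a pair $xy$ \emph{light} if $d_{\HH}(x,y)<5/6$, and \emph{heavy} otherwise. Note that $xx$ is light. For each vertex $x$, put
\[
    C_x:=\{y:xy\text{ is light}\},\qquad W_x:=V\setminus C_x,\qquad c_x:=\mu(C_x),\qquad h_x:=1-c_x,
\]
and
\[
    \tau_x:=\theta h_x^2-e_{L(x)}(W_x).
\]
By Lemma~\ref{LEM:Furedi}, $\tau_x\ge0$.

\begin{proposition}\label{PROP:main}
    Let $t\ge60$, let $\HH$ be $\DD_{3,t+1}$-free, and suppose that $(\HH,\mu)$ is optimal with density $\rho\ge\theta-2/t^2$. Then
    \[
        \rho_t-\rho\ge\frac1{50}\,\E\,\tau_x+\E\Bigl(c_x-\frac1m\Bigr)^2.
    \]
\end{proposition}

\begin{proof}
    We begin with rough bounds that hold at every vertex.

    \begin{claim}\label{CLAIM:rough}
        For every $x$, we have $\tau_x\le2/t^2$ and $c_x\le7/t^2\le\min\{1/500,\,1/(t+1)\}$.
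    \end{claim}

    \begin{proof}
        By Lemma~\ref{LEM:optimal}(a), $1-\rho=\sum_y\mu_y(1-d_{\HH}(x,y))\ge c_x/6$. Hence $c_x\le6(1/t+2/t^2)<1/8$. Also,
        \[
            \rho\le e_{L(x)}(W_x)+2e_{L(x)}(C_x,V)\le\theta(1-c_x)^2-\tau_x+\frac53c_x.
        \]
        Since $2\theta-5/3\ge3/10$, this yields
        \[
            \tau_x+c_x\Bigl(\frac3{10}-c_x\Bigr)\le\theta-\rho\le\frac2{t^2}.
        \]
        The factor $3/10-c_x$ exceeds $1/6$, so $\tau_x\le2/t^2$ and $c_x\le12/t^2\le1/300$. The same factor therefore exceeds $2/7$, and $c_x\le7/t^2$.
    \end{proof}

    Let $\HH'$ consist of the edges of $\HH$ that contain at most one light pair, and let $G_x:=L_{\HH'}(x)$. We keep the weighting $\mu$, and the words light and heavy continue to refer to $\HH$. The set $C_x$ is independent in $G_x$, and $G_x[W_x]=L_{\HH}(x)[W_x]$. Writing
    \[
        b_x:=e_{G_x}(C_x,W_x)=\sum_{y\in C_x}\mu_y\,d_{\HH'}(x,y),
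    \]
    we thus have
    \begin{equation}\label{EQ:rhoG}
        \rho(G_x)=\theta h_x^2-\tau_x+2b_x.
    \end{equation}
    The next claim bounds the discarded edges. In Goldwasser's construction, these are the edges inside the top-level classes.

    \begin{claim}\label{CLAIM:discarded}
        We have $\Prob(xyz\in\HH\setminus\HH')\le\rho\,\E\,c_x^2+\frac1{20}\,\E\,b_x$.
    \end{claim}

    \begin{proof}
        Let $P:=\Prob(xy\text{ and }xz\text{ are light, and }yz\text{ is heavy})$. We first bound $P$. An edge $xyw\in\HH$ with $w\notin C_x\cup C_y$ belongs to $\HH'$, so $d_{\HH}(x,y)\le d_{\HH'}(x,y)+2/500$ for all $x,y$. For a triple counted by $P$, Lemma~\ref{LEM:optimal}(c) therefore gives
        \[
            2d_{\HH'}(x,y)+2d_{\HH'}(x,z)\ge\frac56-\frac8{500}>\frac45.
        \]
        All these triples have $y,z\in C_x$. Summing over them, we get $\frac45P\le4\,\E[c_xb_x]\le\frac4{500}\E\,b_x$, that is,
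        \begin{equation}\label{EQ:P}
            P\le\frac1{100}\,\E\,b_x.
        \end{equation}

        Write $e_x$ for $e_{L_{\HH}(x)}$. If $xyz\in\HH\setminus\HH'$, then either $y,z\in C_x$, or one of $xy,xz$ is heavy and the other two pairs of the triple are light. Hence
        \begin{equation}\label{EQ:discard}
            \Prob(xyz\in\HH\setminus\HH')\le\E\,e_x(C_x)+2P.
        \end{equation}

        Let $xw$ be a light pair and put $Y:=C_x\cap C_w$. Then $x\in Y$, so $\mu(Y)>0$. From $e_x(C_x)\le e_x(Y)+2c_x\,\mu(C_x\setminus C_w)$ and $e_x(Y)\le\mu(Y)\,c_w$, we obtain
        \[
            \frac{e_x(C_x)}{c_x}\le\frac{e_x(Y)}{\mu(Y)}+2\mu(C_x\setminus C_w)
            \qquad\text{and}\qquad
            \frac{e_x(Y)}{\mu(Y)}-\frac{e_x(Y)}{c_w}\le\mu(C_w\setminus C_x).
        \]
        Consequently,
        \[
            \frac{e_x(C_x)}{c_x}\le\frac{e_x(C_w)}{c_w}+2\mu(C_x\setminus C_w)+\mu(C_w\setminus C_x).
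        \]
        Multiply by $\mu_x\mu_w$ and sum over all ordered light pairs $(x,w)$. The left-hand side sums to $\E\,e_x(C_x)$, and the last two terms sum to $3P$. By Lemma~\ref{LEM:optimal}(b), the remaining term sums to
        \[
            \sum_w\frac{\mu_w}{c_w}\sum_{x\in C_w}\mu_x\,e_x(C_w)\le\sum_w\frac{\mu_w}{c_w}\,\rho\,c_w^3=\rho\,\E\,c_w^2.
        \]
        So the right-hand side of~\eqref{EQ:discard} is at most $\rho\,\E\,c_x^2+5P$, and~\eqref{EQ:P} completes the proof.
    \end{proof}

    We next estimate $\Phi$ on a single link of $\HH'$.

    \begin{claim}\label{CLAIM:local}
        For every $x$,
        \[
            \Phi(G_x)\le\frac{h_x^2(mc_x-1)}{t^2}-1.03\,b_x+0.49\,\tau_x.
        \]
    \end{claim}

    \begin{proof}
        We omit the subscript $x$. Partition $W$ as in Lemma~\ref{LEM:Furedi} with $k=t$. Then $B\le\tau$ and $M\le2\tau$. By Claim~\ref{CLAIM:rough}, the largest weight $p$ of a part satisfies
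        \[
            p\le\frac1t+\sqrt\tau\le\frac{1+\sqrt2}t<\frac1{24}.
        \]
        Recall that $U(G)$ is the weight of the triples $(y,z,w)$ with $zw\in G$ and $yz,yw\notin G$. Since $C$ is independent, these triples are of three kinds.

        \begin{enumerate}[label=(\roman*)]
            \item Suppose that $y\in C$ and $z,w\in W$. The non-neighbours of $y$ in $W$ have weight $h-d_G(y)$, and $d_G(y)<5/6$. By the Motzkin--Straus theorem, these triples contribute at most
            \[
                \sum_{y\in C}\mu_y\,\theta\bigl(h-d_G(y)\bigr)^2\le\theta ch^2-\theta\Bigl(2h-\frac56\Bigr)b.
            \]

            \item Suppose that exactly one of $z,w$ lies in $C$, say $z$. Then $y\in C$, or $y$ lies in the part of $w$, or $(y,w)$ is missing. These cases contribute at most $bc$, $bp$ and $cM$, respectively. Allowing for both orders of $z$ and $w$, we get at most $2(c+p)b+4c\tau$.

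            \item Suppose that $y,z,w\in W$. If all three lie in one part, then $(z,w)$ is bad, and such triples contribute at most $pB$. For the others, let $\alpha_y$ and $\beta_y$ be the weights of the non-neighbours of $y$ in its own part and in the rest of $W$. We have $\alpha_y\le p$. Since $xy$ is heavy and $G[W]=L_{\HH}(x)[W]$, we also have $\alpha_y+\beta_y\le1/6$. So the remaining triples contribute at most
            \[
                \sum_{y\in W}\mu_y\bigl(\beta_y^2+2\alpha_y\beta_y\bigr)\le\Bigl(\frac16+p\Bigr)\sum_{y\in W}\mu_y\beta_y=\Bigl(\frac16+p\Bigr)M.
            \]
            The total for this kind is at most $(1/3+3p)\tau$.
        \end{enumerate}
        Adding the three contributions gives
        \begin{equation}\label{EQ:U}
            U(G)\le\theta ch^2-\theta\Bigl(2h-\frac56\Bigr)b+2(c+p)b+\Bigl(\frac13+3p+4c\Bigr)\tau.
        \end{equation}

        Next, $\sum_{y\in W}\mu_yd_G(y)=\theta h^2-\tau+b$ and $d_G(y)^2\ge2\theta h\,d_G(y)-\theta^2h^2$. Hence
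        \[
            S(G)\ge\theta^2h^3+2\theta h(b-\tau).
        \]
        Put $\eta:=\frac{q+2}q\,\theta h=\frac{t+1}t\,h$. By Claim~\ref{CLAIM:rough}, $1\le\eta\le1+1/t$. Using~\eqref{EQ:rhoG}, we get
        \begin{equation}\label{EQ:S}
        \begin{aligned}
            \rho(G)-\frac{q+2}q\,S(G)
            &\le\theta h^2(1-\eta)+2(1-\eta)b+(2\eta-1)\tau\\
            &\le\theta h^2(1-\eta)+\Bigl(1+\frac2t\Bigr)\tau.
        \end{aligned}
        \end{equation}

        Substitute~\eqref{EQ:U} and~\eqref{EQ:S} into the second expression in~\eqref{EQ:Phi}. The terms involving neither $b$ nor $\tau$ add up to
        \[
            \frac{\theta h^2}q\bigl((q-1)c+1-\eta\bigr)
            =\frac{h^2}t\Bigl(qc+\frac ct-\frac1t\Bigr)
            =\frac{h^2(mc-1)}{t^2}.
        \]
        Since $\theta(q-1)/q=1-2/t$, the coefficient of $b$ is at most
        \[
            -\Bigl(1-\frac2t\Bigr)\Bigl(2h-\frac56\Bigr)+2(c+p)\le-\frac{29}{30}\cdot1.16+0.088<-1.03.
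        \]
        The coefficient of $\tau$ is at most
        \[
            \frac13+3p+4c+\frac{t+2}{t(t-1)}\le\frac13+\frac18+\frac4{500}+\frac{62}{3540}<0.49.
        \]
        The claim follows.
    \end{proof}

    It remains to combine the claims. Put $Z:=\E[h_x(mc_x-1)]$. By~\eqref{EQ:rhoG} and Claim~\ref{CLAIM:discarded},
    \[
        \rho\,\E(1-c_x^2)\le\theta\,\E\,h_x^2-\E\,\tau_x+2.05\,\E\,b_x.
    \]
    Since $\rho_t=\theta(m-1)/(m+1)$, we have the identity
    \[
        \theta h_x^2-\rho_t(1-c_x^2)=-\frac{2\theta}{m+1}\,h_x(mc_x-1).
    \]
    Therefore
    \begin{equation}\label{EQ:first}
        (\rho_t-\rho)\,\E(1-c_x^2)\ge\frac{2\theta}{m+1}\,Z+\E\,\tau_x-2.05\,\E\,b_x.
    \end{equation}

    On the other hand, $mh_x=\theta t^2-(mc_x-1)$, and so
    \[
        \frac{h_x^2(mc_x-1)}{t^2}=\frac\theta m\,h_x(mc_x-1)-\frac m{t^2}\,h_x\Bigl(c_x-\frac1m\Bigr)^2.
    \]
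    Lemma~\ref{LEM:global}, applied to $\HH'$, gives $\E\,\Phi(G_x)\ge0$. As $mh_x/t^2\ge0.9$, Claim~\ref{CLAIM:local} now yields
    \begin{equation}\label{EQ:second}
        \frac\theta m\,Z\ge0.9\,\E\Bigl(c_x-\frac1m\Bigr)^2+1.03\,\E\,b_x-0.49\,\E\,\tau_x.
    \end{equation}
    We have $m\ge3541$, so $1.999<2m/(m+1)<2$. Multiply~\eqref{EQ:second} by $2m/(m+1)$ and insert it into~\eqref{EQ:first}. Since $1.999\cdot1.03>2.05$, the resulting coefficient of $\E\,b_x$ is positive. Hence
    \[
        (\rho_t-\rho)\,\E(1-c_x^2)\ge\frac1{50}\,\E\,\tau_x+\E\Bigl(c_x-\frac1m\Bigr)^2.
    \]
    As $0<\E(1-c_x^2)\le1$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:daisy}]
    An optimal $\DD_{3,t+1}$-free pair either has density below $\theta-2/t^2<\rho_t$, or satisfies the hypotheses of Proposition~\ref{PROP:main}. In both cases its density is at most $\rho_t$. Thus $\pi(\DD_{3,t+1})\le\rho_t$. If a projective plane of order $t-1$ exists, then equality holds by Theorem~\ref{THM:Goldwasser}.

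    Conversely, suppose that $\pi(\DD_{3,t+1})=\rho_t$. Take a sequence of optimal $\DD_{3,t+1}$-free pairs $(\HH,\mu)$ whose densities $\rho$ tend to $\rho_t$. Asymptotic notation refers to this sequence, with $t$ fixed. By Proposition~\ref{PROP:main},
    \[
        \E\,\tau_x=o(1)\qquad\text{and}\qquad\E(c_x-1/m)^2=o(1).
    \]
    Call $x$ \emph{typical} if $c_x\le2/(2m-1)$. The typical vertices have total weight $1-o(1)$.

    Draw $v_1,\dots,v_m$ independently from $\mu$. With probability at least $\rho-3/m-o(1)$, the triple $v_1v_2v_3$ is an edge with three heavy pairs and three typical vertices. Given any $i\le m-1$ typical vertices, the next vertex is typical and forms a heavy pair with each of them with probability at least
    \[
        1-\frac{2(m-1)}{2m-1}-o(1)=\frac1{2m-1}-o(1).
    \]
    So, with probability bounded away from zero, $v_1v_2v_3\in\HH$ and all pairs $v_iv_j$ with $i\ne j$ are heavy. In this event the vertices $v_i$ are distinct.

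    For each $x$, partition $W_x$ by applying Lemma~\ref{LEM:Furedi} to $L_{\HH}(x)$ with $k=t$. The probability that $(v_j,v_l)$ is bad or missing in the link of $v_i$, for some distinct $i,j,l$, is at most $3m^3\,\E\,\tau_x=o(1)$. Hence some $\HH$ in the sequence has an $m$-vertex induced subgraph $\mathcal F=\HH[X]$ with the following properties: $\mathcal F$ has an edge, and for every $x\in X$ the link $L_{\mathcal F}(x)$ is a complete multipartite graph on $X\setminus\{x\}$ with at most $t$ parts.

    For distinct $x,y\in X$, define the \emph{line} $\ell(x,y)=\ell(y,x):=\{z\in X:xyz\notin\mathcal F\}$. It consists of $x$ and the part of $L_{\mathcal F}(x)$ containing $y$. Hence $\ell(x,z)=\ell(x,y)$ for every $z\in\ell(x,y)\setminus\{x\}$. Applying this twice gives $\ell(z,w)=\ell(x,y)$ for all distinct $z,w\in\ell(x,y)$. So any two points lie on exactly one line, and each point lies on at most $t$ lines.

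    Since $\mathcal F$ has an edge, every line $\ell$ misses some point $x$. The lines $\ell(x,y)$ with $y\in\ell$ are distinct, so $|\ell|\le t$. The lines through any one point cover the other $m-1=t(t-1)$ points, so each of them has exactly $t$ points. The lines therefore form a $2$-$(q^2+q+1,q+1,1)$ design, that is, a projective plane of order $q=t-1$.
\end{proof}

\section{Proof of Theorem~\ref{THM:all}}\label{SEC:All}

Here we combine Lemma~\ref{LEM:global} with a count of independent triples in the links.

\begin{proof}[Proof of Theorem~\ref{THM:all}]
    Since $\pi(\DD_{r,t+1})$ is nonincreasing in $r$, we may assume that $r=3$. Let $(\HH,\mu)$ be an optimal $\DD_{3,t+1}$-free pair of density $\rho=\theta-\tau$. By Lemma~\ref{LEM:optimal}(a), every link has density $\rho$, so $\tau\ge0$. We must show that $\tau\ge2/(t^2+6t+6)$, and that $\tau\ge2/(t^2+2t+6)$ if all links are $t$-partite. We may therefore assume that $\tau\le2/t^2$.

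    For a weighted graph $G$, let $J(G):=\Prob(yz,yw,zw\notin G)$. Then
    \[
        U(G)+J(G)=\Prob(yz,yw\notin G)=1-2\rho(G)+S(G).
    \]
    Write $S,T,U,J$ for the averages of these parameters over the links $L(x)$. By the last identity and~\eqref{EQ:identity},
    \[
        T+2U=1-\rho-J.
    \]
    Neighbourhoods in a link are $K_{q+1}$-free, so $T\ge S/q$ by the Motzkin--Straus theorem. Lemma~\ref{LEM:global} gives $T+qU\ge2S/q$. Since $q\ge2$ and $S\ge\rho^2\ge\theta^2-2\theta\tau$, it follows that
    \begin{align*}
        \frac1t+\tau-J
        &=\Bigl(1-\frac2q\Bigr)T+\frac2q\,(T+qU)\\
        &\ge\frac{t+1}{q^2}\,S
        \ge\frac1t+\frac1{t^2}-\frac{2(t+1)}{t(t-1)}\,\tau.
    \end{align*}
    For $t\ge3$ we have $\frac{2(t+1)}{t(t-1)}\le\frac{2t+6}{t^2}$, and hence
    \begin{equation}\label{EQ:all}
        (t^2+2t+6)\,\tau\ge1+t^2J.
    \end{equation}

    If a link is $t$-partite, then three random vertices lie in one of its parts with probability at least $1/t^2$. So if all links are $t$-partite, then $J\ge1/t^2$, and~\eqref{EQ:all} gives the bound on $\pilink(t)$.

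    In general, apply Lemma~\ref{LEM:Furedi} to a link $G$, with $W=V$ and $k=t$. By Cauchy--Schwarz,
    \[
        \sum_i\mu(V_i)^3\ge\Bigl(\sum_i\mu(V_i)^2\Bigr)^2=\Bigl(\frac1t+I\Bigr)^2\ge\frac1{t^2}+\frac{2I}t.
    \]
    A triple inside one part is independent unless it contains a bad pair. Therefore
    \begin{align*}
        J(G)&\ge\frac1{t^2}+\frac{2I}t-3\Bigl(\frac1t+\sqrt I\Bigr)(\tau-I)\\
        &\ge\frac1{t^2}-\frac{3\tau}t+\frac{5I}t-3\tau\sqrt I
        \ge\frac1{t^2}-\frac{3\tau}t-\frac{9t\tau^2}{20}
        \ge\frac1{t^2}-\frac{4\tau}t,
    \end{align*}
    where we completed the square in $\sqrt I$ and then used $\tau\le2/t^2$. Thus $t^2J\ge1-4t\tau$, and~\eqref{EQ:all} gives $(t^2+6t+6)\,\tau\ge2$.
\end{proof}

\end{document}
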